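\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[On filling discs and minimal spheres]
{On filling discs and minimal spheres under lower Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quadratic isoperimetric inequality for loops in noncollapsed
Riemannian manifolds with Ricci curvature bounded below.
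To move loops away from the almost singular part without changing their
local homotopy classes, we use a lower bound for the connection
Laplacians of flat bundles, which is obtained on the total spaces of
principal bundles. As applications we bound the length of a shortest
closed geodesic and, when the fundamental group is finite, the area of a
smallest minimal $2$-sphere, in every dimension.
\end{abstract}
\maketitle

\section{Introduction}
Let $(X,g)$ be a complete Riemannian manifold and $\gamma$ a Lipschitz
loop of length $|\gamma|$. The filling area of $\gamma$ in an open set
$\Omega\subset X$ is
\begin{align*}
\Fill_\Omega(\gamma):=\inf\{{\rm Area}(u);\
u\colon D^2\to\Omega\mbox{ is Lipschitz},\ u|_{\partial D^2}=\gamma\}.
\end{align*}
On a fixed closed manifold, short loops satisfy the quadratic
isoperimetric inequality $\Fill_X(\gamma)\le C|\gamma|^2$. We ask whether
filling areas can be estimated by a lower bound of the Ricci curvature and
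a lower bound of the volume alone. In this class there is no uniform
radius of contractibility, and the Betti numbers are unbounded.

Some related facts are known. In \cite{Perelman}, Perelman showed that
balls of almost maximal volume are contractible in larger balls.
In \cite{PanWei}, Pan and Wei proved that noncollapsed Ricci limit spaces
are semi-locally simply connected. These arguments control the diameter of
a homotopy, but not its area. Lipschitz contractions exist locally in
Alexandrov spaces by Mitsuishi and Yamaguchi \cite{MY}. The recent preprint
\cite{OpenAI} constructs bi-Lipschitz coordinates around each regular point
of a noncollapsed RCD space, which gives a quadratic inequality near such a
point, but not near the singular set.

The question is tied to the size of minimal submanifolds.
In \cite{NR03}, Nabutovsky and Rotman bounded the length of a shortest closed
geodesic by the diameter, the volume and a lower bound of the sectional
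curvature. In \cite{NR06} they bounded the least area of a stationary
$2$-varifold by a filling function. Rotman \cite{Rotman} treated closed
geodesics when the Ricci curvature is positive. For closed $4$-manifolds with
\begin{align*}
|\Ric_g|\le 3,\quad \vol X\ge v,\quad \diam X\le D,
\end{align*}
Wu and Zhu bounded the length of a shortest closed geodesic \cite{WZ22} and,
if $H_1(X)=0$, the homological filling function and the least area of a
stationary integral $2$-varifold \cite{WZ20}. They use a bubble tree
decomposition which is special to dimension four and to two-sided bounds.
To our knowledge it has remained open whether loops, closed geodesics and
minimal surfaces obey such bounds in higher dimensions, or without the
upper bound of the Ricci curvature.

We remove both restrictions. For $n\ge2$ and $0<\nu\le1$, let $\M(n,\nu)$
be the class of complete connected Riemannian $n$-manifolds with
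\begin{align*}
\Ric_g\ge-(n-1)g,\quad
\vol B(y,t)\ge\nu\omega_nt^n\quad(y\in X,\ 0<t\le1),
\end{align*}
where $\omega_n$ is the volume of the unit ball of $\R^n$.

\begin{thm}\label{main}
Given $n,\nu$ and $L\ge1$, there is $C=C(n,\nu,L)$ with the following
property. Let $X\in\M(n,\nu)$ and $0<r\le L$, and let $\gamma$ be a
Lipschitz loop in $B(x,r)$ which is contractible in $B(x,r)$ and satisfies
$|\gamma|\le Lr$. Then
\begin{align*}
\Fill_{B(x,2r)}(\gamma)\le Cr^2.
\end{align*}
Moreover, $\gamma$ can be contracted, with its base point fixed, through
loops of length at most $Cr$.
\end{thm}

Short loops need not be contractible in this class, as the free
$\Z_2$-quotient of the Eguchi-Hanson space shows. Without any
topological assumption we have the next statement.

\begin{cor}\label{quadratic}
There are $\ell_0,C>0$ depending only on $n,\nu$ such that every Lipschitz
loop $\gamma$ in $X\in\M(n,\nu)$ with $|\gamma|\le\ell_0$ has an iterate
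$\gamma^m$ with
\begin{align*}
1\le m\le\nu^{-1},\quad \Fill_X(\gamma^m)\le C|\gamma|^2.
\end{align*}
In particular $m=1$ if $\nu>1/2$. If $\Ric_g\ge0$ and the asymptotic volume
ratio of $X$ is at least $\nu$, this holds for loops of any length.
\end{cor}

Theorem \ref{limit} gives a version for limit spaces. The volume bound
cannot be dropped from Theorem \ref{main}; see Remark \ref{berger}.
Combining Theorem \ref{main} with min-max arguments, we obtain closed
geodesics and minimal surfaces of controlled size. The surfaces are
branched minimal spheres, and not only varifolds.

\begin{thm}\label{application}
Given $n\ge2$ and $v,D>0$, there is $C=C(n,v,D)$ such that every closed
connected Riemannian manifold $(X,g)$ with
\begin{align*}
\dim X=n,\quad \Ric_g\ge-(n-1)g,\quad \vol X\ge v,\quad \diam X\le D
\end{align*}
has a nonconstant closed geodesic of length at most $C$. If $\pi_1(X)$ is
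finite, there is also a nonconstant branched minimal immersion $S^2\to X$
of area at most $C$.
\end{thm}

One step of our proof resembles the method by which Hattori \cite{Hattori}, following
Kasue \cite{Kasue} and Lott \cite{Lott}, bounds the eigenvalues of
connection Laplacians from below. He regards sections of an associated
bundle as equivariant functions on the principal bundle, whose total space
inherits a lower Ricci curvature bound. We prove a similar bound for the flat bundles
defined by local fundamental groups. If the almost Euclidean part of a ball
did not carry the whole holonomy, we could cut off a parallel section and
violate the eigenvalue bound. Hence a loop can be moved into the almost
Euclidean part within its local homotopy class. If the ball is close to a
cone, the loop then slides to the vertex through almost Euclidean balls.
This fills a loop of size $r$ except for $O(\theta^{-1})$ holes of size
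$\theta r$, and the process can be iterated since
$\theta^{-1}\cdot\theta^2$ is small.

Section \ref{sec regular} collects the results on Ricci curvature that we
use, and Section \ref{sec groups} treats local fundamental groups by
Anderson's volume argument \cite{Anderson}. The eigenvalue bound and its
consequence for paths are in Section \ref{sec bundles}.
In Section \ref{sec discs} we fill loops in almost Euclidean balls, and in
Section \ref{sec subdivision} we subdivide general loops.
The iteration is carried out in Section \ref{sec main}. Repeated subdivision
of loops is a device of Gromov \cite[Section 5.F]{Gromov}, and the counting
of bad scales comes from Cheeger and Naber \cite{CN}. The interplay between
local covers and volume ratios also appears in \cite{PanWei}.
Section \ref{sec application} contains the proof of
Theorem \ref{application}. Our constants are not explicit.

\section{Volume ratios and regular points}\label{sec regular}
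Until the end of Section \ref{sec main} we let $X\in\M(n,\nu)$.
Let $v_n(t)$ be the volume of a ball of radius $t$ in hyperbolic $n$-space
and put
\begin{align*}
\Theta(y,t):=\vol B(y,t)/v_n(t).
\end{align*}
By the Bishop-Gromov inequality $\Theta(y,\cdot)$ is nonincreasing, and on
$(0,1]$ it takes values in $[\nu\omega_n/v_n(1),1]$. For $R\le1$ we also have
the Poincar\'e inequality \cite{Buser}\cite{CC96}
\begin{align}
\inf_c\int_{B(y,R)}|f-c|^2\le C(n)R^2\int_{B(y,2R)}|df|^2.\label{poincare}
\end{align}
Both facts are local. In an incomplete manifold with $\Ric\ge-(n-1)$,
volume comparison holds for relatively compact balls, and
\eqref{poincare} holds if $B(y,3R)$ is relatively compact.

For $0<\eps<1$ define the regularity radius by
\begin{align*}
R_\eps(y):=\sup\{t\in(0,1];\ \Theta(y',t)>1-\eps
\mbox{ for all }y'\in B(y,t)\}.
\end{align*}
It is positive, and it is $1$-Lipschitz by the monotonicity of $\Theta$.
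We use the following three known results.

\begin{thm}[\cite{CC96}\cite{CC97}]\label{cone}
Let $z_i\in X_i\in\M(n,\nu)$, $\delta_i\to0$ and $0<r_i\le\delta_i^2$. If
\begin{align*}
\Theta(z_i,\delta_ir_i)-\Theta(z_i,r_i/\delta_i)\le\delta_i,
\end{align*}
then a subsequence of $(X_i,r_i^{-2}g_i,z_i)$ converges in the pointed
Gromov-Hausdorff sense to a metric cone based at its vertex. The volumes of
balls converge to the $n$-dimensional Hausdorff measures of the limit balls.
\end{thm}

\begin{thm}[\cite{CC97}\cite{CC00}]\label{chart}
For every $\eta>0$ there is $\eps=\eps(n,\eta)>0$ with the following
property. If $0<r<\eps R_\eps(x)$, there are a compact subset $A$ of the
Euclidean ball $B^n(0,10r)$ and a $2$-bi-Lipschitz embedding
$\varphi\colon A\to X$ such that $B^n(0,10r)\setminus A$ has measure at most
$\eta r^n$, and every point of $B(x,2r)$ is within distance $\eta r$ of
$\varphi(A\cap B^n(0,3r))$.
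\end{thm}

Here $\varphi$ is the inverse of a harmonic almost splitting map, restricted
to the set where the maximal function of its error is small. These are the
charts in the rectifiability theorem of \cite{CC00}.

\begin{thm}[\cite{CJN}]\label{strata}
For $y\in X$ and $0<t\le s\le1$,
\begin{align*}
\vol\left(\{R_\eps<t\}\cap B(y,s)\right)\le C(n,\nu,\eps)\,t^2s^{n-2}.
\end{align*}
\end{thm}

This is the volume estimate of \cite{CJN} for the neighborhoods of the
$(n-2)$-th quantitative stratum. It takes the above form because a
noncollapsed ball which is almost $(n-1)$-symmetric is almost Euclidean
\cite{CC97}.

\section{Local fundamental groups}\label{sec groups}
Put $N:=\lfloor\nu^{-1}\rfloor$, so that $(N+1)\nu>1$. Fix $\Lambda\ge10N$
and $0<s_0\le\Lambda^{-1}$, depending only on $n,\nu$, such that
\begin{align}
v_n(\Lambda s/2+3Ns)<\min\{(N+1)\nu,\,4/3\}\cdot\omega_n(\Lambda s/2)^n
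\label{Lambda}
\end{align}
for $0<s\le s_0$. For such $s$ define
\begin{align*}
G(y,s):={\rm Im}\left(\pi_1(B(y,s),y)\to\pi_1(B(y,\Lambda s),y)\right).
\end{align*}

\begin{lem}\label{groups}
Let $0<s'\le s\le s_0$.
\begin{itemize}
\item[$(1)$] The order of $G(y,s)$ is at most $N$, and every element is
represented by a loop in $B(y,s)$ of length at most $3Ns$.
\item[$(2)$] If $\pi_1(B(y,s'),y)\to G(y,s)$ is not surjective, then
$\Theta(y,s')\ge\frac32\Theta(y,\Lambda s)$.
\end{itemize}
\end{lem}
\begin{proof}
Cutting a loop into short arcs and joining their ends to $y$ by minimal
geodesics, we see that $G:=G(y,s)$ is generated by loops in $B(y,s)$ of
length less than $3s$. Let $(\tilde B,\tilde y)$ be the universal cover of
$B(y,\Lambda s)$ and put $t:=\Lambda s/2$. Lift the minimal geodesics from
$y$ to the points of $B(y,t)$ outside the cut locus. Their endpoints form a
subset of $B(\tilde y,t)$ of volume $\vol B(y,t)$, whose translates under
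deck transformations are disjoint. So if $G$ has $k$ distinct elements of
word length at most $N$, then
\begin{align}
k\vol B(y,t)\le\vol B(\tilde y,t+3Ns)\le v_n(t+3Ns).\label{packing}
\end{align}
The ball in the middle is relatively compact since $t+3Ns<\Lambda s$.
If $|G|>N$ we may take $k=N+1$, contrary to \eqref{Lambda}. Thus $|G|\le N$
and all elements have word length at most $N$, which gives $(1)$.

Let $H\neq G$ be the image in $(2)$. The ball $B(\tilde y,s')$ lies in an
$|H|$-sheeted cover of $B(y,s')$. By \eqref{packing} and volume comparison
in $\tilde B$,
\begin{align*}
|G|\vol B(y,t)\le v_n(t+3Ns)\,|H|\,\Theta(y,s').
\end{align*}
Since $|G|\ge2|H|$ and $v_n(t+3Ns)\le\frac43v_n(t)$, we get
$\Theta(y,s')\ge\frac32\Theta(y,t)\ge\frac32\Theta(y,\Lambda s)$.
\end{proof}

\section{Flat bundles}\label{sec bundles}
\subsection{A lower bound for the connection Laplacian}
Put $a:=20N$, and let $y\in X$ and $0<s\le s_1:=a^{-N}s_0$.
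Let $(\tilde B,\tilde y)$ be the universal cover of $B(y,\Lambda a^Ns)$.
For $0\le j\le N$ let $G_j$ be the image of $\pi_1(B(y,a^js),y)$ in its deck
group. These $N+1$ groups increase with $j$ and have order at most $N$.
Hence $G_j=G_{j+1}$ for some $j<N$. Put
\begin{align*}
G:=G_j,\quad t:=a^js,
\end{align*}
and let $P\subset\tilde B$ be the component of the preimage of $B(y,at)$
containing $\tilde y$. Then $\pi\colon P\to B(y,at)$ is a principal
$G$-bundle.

Since $G$ is finite, its unique connection is flat, and the metric on $P$
used in \cite{Hattori} is just $\pi^*g$. In particular $\Ric\ge-(n-1)$ on
$P$. For an orthogonal representation $(\rho,V)$ of $G$, a section $\tau$ of
$E_\rho:=P\times_\rho V$ corresponds to an equivariant function
$\hat\tau\colon P\to V$, with $|\hat\tau|=|\tau|\circ\pi$ and
$|d\hat\tau|=|\nabla\tau|\circ\pi$.

\begin{prop}\label{gap}
If $V^G=\{0\}$, every locally Lipschitz section $\tau$ of $E_\rho$ satisfies
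\begin{align*}
\int_{B(y,t)}|\tau|^2\le C(n,\nu)\,t^2\int_{B(y,at)}|\nabla\tau|^2.
\end{align*}
\end{prop}
\begin{proof}
Put $P':=\pi^{-1}(B(y,t))$. Since $G=G_j$, Lemma \ref{groups} shows that the
fiber over $y$ lies within distance $3Nt$ of $\tilde y$ in $P$.
So $P'\subset B(\tilde y,4Nt)$, while $B(\tilde y,12Nt)$ is relatively
compact in $P$. The integral of $\hat\tau$ over $P'$ is a $G$-invariant
vector, hence zero. By \eqref{poincare} on $P$,
\begin{align*}
\int_{P'}|\hat\tau|^2=\inf_{c\in V}\int_{P'}|\hat\tau-c|^2
\le C(n)(4Nt)^2\int_P|d\hat\tau|^2.
\end{align*}
Divide both sides by $|G|$.
\end{proof}

\subsection{Paths in the regular part}
\begin{prop}\label{paths}
For $0<\eps<1$ there are $K\ge1$ and $\kappa>0$, depending only on
$n,\nu,\eps$, with the following property. For $y\in X$ and $0<s\le s_1$
there is an open set $U(y,s)\subset B(y,s)$ such that
\begin{itemize}
\item[$(1)$] $\vol(B(y,s)\setminus U(y,s))<\frac12\nu\omega_n(s/4)^n$,
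\item[$(2)$] every path in $B(y,s)$ with endpoints in $U(y,s)$ is homotopic
in $B(y,Ks)$, with fixed endpoints, to a path of length at most $Ks$ along
which $R_\eps\ge\kappa s$.
\end{itemize}
\end{prop}
\begin{proof}
Let $t,G,P$ be as above, and let $\mathfrak m$ be the normalized volume
measure of $B(y,t)$. For $0<\mu<1/2$ put
\begin{align*}
\chi:=\min\left\{1,\max\left\{0,
\frac{\log(R_\eps/(\mu^2t))}{\log(1/\mu)}\right\}\right\},\quad
W:=\{\chi>0\}\cap B(y,at).
\end{align*}
Apply Theorem \ref{strata} to the dyadic ranges of $R_\eps$ between $\mu^2t$
and $\mu t$. We obtain
\begin{align}
\mathfrak m(\{\chi<1\})+\frac{t^2}{\vol B(y,t)}\int_{B(y,at)}|d\chi|^2
\le\frac{C(n,\nu,\eps)}{\log(1/\mu)}.\label{cutoff}
\end{align}

First we find a large component of $W$. If $W'$ is a union of components of
$W$, then $\chi1_{W'}$ is locally Lipschitz on $B(y,at)$. It equals $1$ on
$W'\cap\{\chi=1\}$ and $0$ outside $W'$. So \eqref{poincare} and
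\eqref{cutoff} give
\begin{align*}
\min\{\mathfrak m(W'),1-\mathfrak m(W')\}\le\eta,\quad
\mathfrak m(\{\chi<1\})\le\eta,
\end{align*}
where $\eta=C'(n,\nu,\eps)/\log(1/\mu)$. Suppose $\eta<1/4$. If all components
had measure at most $\eta$, then by adding them one at a time we would get
$W'$ with $\eta<\mathfrak m(W')\le2\eta$, which is impossible.
Hence some component $U$ has $\mathfrak m(U)\ge1-\eta$.
Put $U(y,s):=U\cap B(y,s)$. Since $s\le t\le a^Ns$, condition $(1)$ holds for
small $\mu$.

Next we show that $\pi^{-1}(U)$ is connected for small $\mu$. If it is not,
the holonomy group $H$ of $P|_U$ is a proper subgroup of $G$. Let $V$ be the
space of real functions on $G/H$ with sum zero. Then $V^G=\{0\}$ and
$V^H\neq\{0\}$, so $E_\rho|_U$ has a parallel section $\sigma$ of unit length.
Extend $\tau:=\chi\sigma$ by zero to $B(y,at)$. This section is locally
Lipschitz, and
\begin{align*}
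|\nabla\tau|\le|d\chi|,\quad \int|\tau|^2d\mathfrak m\ge1-2\eta\ge\frac12.
\end{align*}
By \eqref{cutoff} this contradicts Proposition \ref{gap} when $\mu$ is small.
We now fix $\mu=\mu(n,\nu,\eps)$.

It remains to control lengths. Put $u:=\mu^2t/10$ and take a maximal
$u$-separated subset of $\pi^{-1}(U)$ for the distance of $\tilde B$.
The balls of radius $u/2$ around its points are disjoint, have volume at
least $\nu\omega_n(u/2)^n$, and lie in $B(\tilde y,2at)$. So the number of
points is bounded in terms of $n,\nu,\eps$.
Given a path as in $(2)$, lift it to $P$. Since $\pi^{-1}(U)$ is connected,
the endpoints of the lift are linked by a chain of distinct points of the
separated set, with steps shorter than $2u$. Join consecutive points by
minimal geodesics and project to $X$. As $\tilde B$ is simply connected, the
new path is homotopic to the given one in $B(y,\Lambda a^Ns)$. Its length is
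at most $C(n,\nu,\eps)s$, and $R_\eps\ge\mu^2t-2u\ge\mu^2s/2$ along it.
\end{proof}

\section{Discs in the regular part}\label{sec discs}
We use the following elementary remark several times. In a fixed compact
subset of $X$, all sufficiently short loops can be coned off in normal
coordinates. The cone has area at most $|\gamma|^2$, its Lipschitz constant
is at most an absolute multiple of that of $\gamma$, and it contracts
$\gamma$ through loops of length at most $2|\gamma|$. We call such loops
\emph{tiny}. The threshold depends on $X$ and on the compact set, but it will
not enter any estimate.

\begin{prop}\label{regular discs}
There are $\eps_0,c_0,C_0>0$ depending only on $n$ such that a Lipschitz loop
$\gamma$ through $x$ with $0<|\gamma|\le c_0R_{\eps_0}(x)$ bounds a Lipschitz
disc in $B(x,C_0|\gamma|)$ of area at most $C_0|\gamma|^2$.
\end{prop}
\begin{proof}
Let $k$ be a large integer, $0<\eta\le1/k$, and $\eps_0:=\eps(n,\eta)$ as in
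Theorem \ref{chart}. Assume $|\gamma|<\eps_0R_{\eps_0}(x)$ and rescale so that
$|\gamma|=1$. In this proof $C$ denotes absolute constants.

Parametrize $\gamma$ with constant speed on the boundary of $S:=[0,1]^2$, and
take equally spaced points $b_1,\ldots,b_k\in\partial S$. Choose
$p_j\in A\cap B^n(0,3)$ with $d(\varphi(p_j),\gamma(b_j))\le\eta$. Then
$|p_j-p_{j+1}|\le6/k$, so there is a $C$-Lipschitz map
$c\colon S\to\overline{B^n(0,3)}$ with $c(b_j)=p_j$. By Fubini's theorem there
is $w\in B^n(0,1/k)$ such that $\{q\in S;\,c(q)+w\notin A\}$ has area at most
$\eta k^n/\omega_n$. Put
\begin{align*}
Z:=\{q\in S;\ c(q)+w\in A,\ d(q,\partial S)\ge1/k\},
\end{align*}
and define $f$ by $f=\varphi(c+w)$ on $Z$ and $f=\gamma$ on $\partial S$.
If $q\in Z$, $b\in\partial S$ and $b_j$ is nearest to $b$, then
\begin{align*}
d(f(q),f(b))\le2|c(q)+w-p_j|+2/k\le C(|q-b|+1/k)\le2C|q-b|.
\end{align*}
Thus $f$ is $C$-Lipschitz on the closed set $Z\cup\partial S$. Its complement
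$O$ in $S$ has area at most $4/k+\eta k^n/\omega_n$.

We extend $f$ by Whitney's method. Decompose $O$ into dyadic squares whose
sides are comparable to their distances from $\partial O$. At each vertex of
the decomposition let $f$ take its value at a nearest point of $\partial O$,
and map the edges to minimal geodesics. Then $f$ is $C$-Lipschitz on the
boundary of each square. For all but finitely many squares the boundary loop
is tiny, and we cone it off. The extension is locally $C$-Lipschitz and
continuous up to $\partial O$. So we obtain a Lipschitz map of area at most
$C$, defined on $S$ minus finitely many open squares. The boundary loops
$\gamma_j$ of these squares satisfy
\begin{align*}
\sum_j|\gamma_j|^2\le C\,(4/k+\eta k^n/\omega_n).
\end{align*}
Fix $k$, and then $\eta$, so that the right hand side is at most $1/4$.

In the original scale, we have filled $\gamma$ inside $B(x,C_1|\gamma|)$ with
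area at most $C_1|\gamma|^2$, up to finitely many holes with
$\sum_j|\gamma_j|^2\le|\gamma|^2/4$. Here $C_1\ge1$ is absolute.
Repeat the construction for the holes. Lengths are at least halved at each
step, so everything stays in $B(x,2C_1|\gamma|)$. If $c_0$ is small, then
$R_{\eps_0}\ge R_{\eps_0}(x)/2>|\gamma|/\eps_0$ on this ball, and the
construction can indeed be repeated. After finitely many steps all holes are
tiny. The total area is at most $2C_1|\gamma|^2$.
\end{proof}

From now on we put $\eps:=\eps_0/2$, and $K,\kappa$ are the constants of
Proposition \ref{paths} for this $\eps$. They depend only on $n,\nu$.

\section{Subdivision of loops}\label{sec subdivision}
\begin{definition}
An \emph{$r$-cell centered at $x$} is a Lipschitz loop of length at most $r$
which lies in $B(x,r)$ and is contractible there.
For a Lipschitz loop $\gamma$, let $w(\gamma)$ be the infimum of the numbers
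$W$ such that $\gamma$ can be contracted, with its base point fixed, through
loops of length at most $W$.
\end{definition}

Moving the base point along $\gamma$ changes $w(\gamma)$ by at most
$2|\gamma|$. Suppose that a finite graph is mapped to $\Omega$ by a Lipschitz
map, and that $\gamma$ is homotopic in the graph to a product of conjugates of
loops $\gamma_1^{\pm1},\ldots,\gamma_k^{\pm1}$. Maps which factor through a
graph have zero area, hence
\begin{align}
\Fill_\Omega(\gamma)\le\sum_j\Fill_\Omega(\gamma_j).\label{subadditive}
\end{align}

\subsection{Arbitrary scales}
\begin{prop}\label{coarse}
For $L\ge1$ and $0<\theta<1$ there is $Q=Q(n,\nu,L,\theta)\ge1$ with the
following property. For $\gamma,x,r$ as in Theorem \ref{main}, there are at
most $Q$ loops $\gamma_j$, which are $\theta r$-cells centered in $B(x,r)$,
such that \eqref{subadditive} holds for every
$\Omega\supset B(x,(1+\theta)r)$, and
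\begin{align}
w(\gamma)\le Qr+\max_jw(\gamma_j).\label{width}
\end{align}
\end{prop}
\begin{proof}
In this proof, bounded means bounded in terms of $n,\nu,L,\theta$. Put
$s:=r\min\{\theta/(4\Lambda),s_0/(3L)\}$ and take a maximal $s$-separated set
$\{y_\alpha\}$ in $B(x,r)$. Its cardinality is bounded.

We define a $2$-complex $Y$ with vertices $y_\alpha$. For each ordered pair
with $d(y_\alpha,y_\beta)<3s$, including $\alpha=\beta$, consider the paths
from $y_\alpha$ to $y_\beta$ in $B(y_\alpha,3s)$ up to homotopy in
$B(y_\alpha,3\Lambda s)$. By Lemma \ref{groups} there are at most $N$ classes,
and each has a representative in $B(y_\alpha,3s)$ of length at most $12Ns$.
These representatives are the edges of $Y$. Attach a face along each closed
path of three edges which is a $\theta r$-cell centered at one of its
vertices. The numbers of edges and faces are bounded.

Divide $\gamma$ into a bounded number $k\ge3$ of arcs of length at most $s$.
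There are a null-homotopy $u\colon D^2\to B(x,r)$ and a triangulation of $D^2$
whose boundary edges are these arcs, such that the image of each triangle has
diameter at most $s$. Indeed, start from a fine triangulation of any
null-homotopy, containing the division points. Along each subdivided arc attach
a polygon with one new side, map the polygon into that arc, and triangulate it.

For each vertex $q$ choose $y(q)\in\{y_\alpha\}$ with $d(y(q),u(q))<s$, and a
minimal geodesic between these points. Orient the edges of the triangulation.
An edge $qq'$ gives the path
\begin{align*}
y(q)\to u(q)\to u(q')\to y(q')
\end{align*}
in $B(y(q),3s)$, and its class is an edge of $Y$. The boundary of a triangle
goes to a loop of length at most $36Ns\le\theta r$. This loop is contractible
in the ball of radius $3(\Lambda+1)s\le\theta r$ around any of its vertices, so
it bounds a face. Hence the path $\gamma'$ of $k$ edges assigned to
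$\partial D^2$ is contractible in $Y$. Moreover, $\gamma$ and $\gamma'$ differ
by $k$ loops, each formed by an arc, two geodesics and an edge. These are
$\theta r$-cells centered at vertices of $Y$.

Up to combinatorial isomorphism, $(Y,\gamma')$ belongs to a finite list which
depends only on $n,\nu,L,\theta$. For each contractible pair in the list, fix
a reduction of $\gamma'$ to the trivial path by inserting and deleting
backtracks and boundaries of faces. The number of moves and the combinatorial
lengths of the intermediate paths are then bounded. Let the $\gamma_j$ be the
$k$ loops above and the faces used in the reduction, with repetitions.
This gives \eqref{subadditive}. Performing the moves one at a time, each by a
contraction of the corresponding loop, gives \eqref{width}.
\end{proof}

\subsection{Conical scales}
The number $Q$ may be much larger than $\theta^{-2}$, so
Proposition \ref{coarse} alone does not bound the area. At most scales a
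much better subdivision is available. Fix
\begin{align}
\theta:=\min\left\{\frac1\Lambda,\frac1{12(K+1)}\right\},\quad
b:=\frac{6(K+1)}{\theta},\quad\mbox{so that}\quad b\theta^2\le\frac12.
\label{theta}
\end{align}

\begin{definition}\label{def good}
Let $0<\delta\le s_1$ and $0<r\le\delta^2$. A point $z$ is
\emph{$\delta$-good at scale $r$} if
\begin{itemize}
\item[$(i)$] $\Theta(z,\delta r)-\Theta(z,r/\delta)\le\delta$,
\item[$(ii)$] every loop in $B(z,\theta r/\Lambda)$ which is contractible in
$B(z,10r)$ is contractible in $B(z,\theta r)$.
\end{itemize}
\end{definition}

\begin{lem}\label{bad scales}
Let $r_k:=\theta^kr_0$ with $r_0\le\delta^2$. Every $z\in X$ is $\delta$-good
at scale $r_k$ for all but at most $J=J(n,\nu,\delta)$ integers $k\ge0$.
\end{lem}
\begin{proof}
The intervals $[\delta r_k,r_k/\delta]$ have bounded overlap, and the total
variation of $\Theta(z,\cdot)$ is at most $1$. So $(i)$ fails a bounded number
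of times.

Put $H_k:=G(z,r_{k+1}/\Lambda)\subset\pi_1(B(z,r_{k+1}),z)$. Inclusions induce
homomorphisms $\iota_k\colon H_k\to H_{k-1}$. If $\iota_k$ is not surjective,
then Lemma \ref{groups} and $\theta\le\Lambda^{-1}$ give
$\Theta(z,r_{k+2})\ge\frac32\Theta(z,r_k)$. This happens a bounded number of
times. Along a string of surjections the orders are monotone and at most $N$,
so at most $N$ maps in the string fail to be injective. Thus $\iota_k$ is
injective with boundedly many exceptions. If $\iota_k$ and $\iota_{k-1}$ are
injective, then $H_k$ injects into $\pi_1(B(z,r_{k-1}),z)$.
Since $r_{k-1}\ge10r_k$, this implies $(ii)$.
\end{proof}

\begin{lem}\label{annulus}
There are $\delta=\delta(n,\nu)\in(0,s_1]$ and $C_2=C_2(n,\nu)$ with the
following property. Let $r\le\delta^2$ and $s:=\theta r/(K+1)$, and let $z$
satisfy $(i)$ of Definition \ref{def good}. Let $\gamma'$ be a Lipschitz loop in
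$B(z,4r)\cap\{R_\eps\ge\kappa s\}$ with $|\gamma'|\le5Kr$. Then a Lipschitz
annulus in $B(z,6r)$ of area at most $C_2r^2$ joins $\gamma'$ to a loop
$\gamma''$ in $B(z,\theta r/\Lambda)$ with $|\gamma''|\le\theta r$.
\end{lem}
\begin{proof}
Put $C_2:=750KC_0$ and suppose that there are counterexamples
$(X_i,z_i,r_i,\gamma_i')$ with $\delta_i\to0$. We measure distances in units of
$r_i$. By Theorem \ref{cone} we may assume that $(X_i,z_i)$ converges to a
cone. We may also assume that $\gamma_i'$, parametrized on $[0,1]$ with
constant speed, converges to a $5K$-Lipschitz loop $\gamma'_\infty$. Put
\begin{align*}
u:=\frac{\kappa\theta}{2(K+1)},\quad\lambda_0:=\frac{\theta}{10K\Lambda}.
\end{align*}
By volume convergence, a ball of radius $u$ whose center is at distance less
than $u$ from $\gamma'_\infty$ has measure at least $(1-\eps)\omega_nu^n$.
Applying the dilation of the cone by $\lambda\in[\lambda_0,1]$, the same holds
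with $\lambda u$ and $\lambda\gamma'_\infty$ in place of $u$ and
$\gamma'_\infty$. Hence, if $q_i\in X_i$ converges to a point of
$\lambda\gamma'_\infty$, volume convergence and $\eps_0=2\eps$ give
\begin{align}
R_{\eps_0}(q_i)\ge\lambda_0u/2\quad\mbox{for large }i.\label{still regular}
\end{align}

Fix $0<h\le1$ with $5h\le c_0\lambda_0u/2$ and $5C_0h\le1$. Divide $[0,1]$ at
points $t_\alpha$ into at most $6K/h$ intervals of length at most $h/(5K)$.
Divide $[\lambda_0,1]$ at points $\lambda_\beta$ into at most $5/h$ intervals of
length at most $h/4$. Adjacent points of the grid
$\lambda_\beta\gamma'_\infty(t_\alpha)$ are at distance at most $h$.
Approximate this finite grid in $X_i$, using $\gamma_i'(t_\alpha)$ for the outer
row. Join adjacent points by the arcs of $\gamma_i'$ in the outer row and by
minimal geodesics elsewhere.

For large $i$ each quadrilateral has length at most $5h$. By
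\eqref{still regular} and Proposition \ref{regular discs}, it bounds a disc in
$B(z_i,6)$ of area at most $25C_0h^2$. These discs form an annulus of area at
most $C_2$. Its inner boundary has length at most $5K\lambda_0+o(1)<\theta$ and
lies within distance $4\lambda_0+o(1)<\theta/\Lambda$ of $z_i$ at its vertices.
Its edges stay within $(5K/2)\lambda_0+o(1)$ of these vertices, so it lies in
$B(z_i,\theta/\Lambda)$. This is a contradiction.
\end{proof}

We fix this $\delta$ and simply say that a point is good at scale $r$.

\begin{prop}\label{fine}
Let $r\le\delta^2$ and let $\gamma$ be an $r$-cell centered at $x$. Suppose that
some $z\in B(x,2r)$ is good at scale $r$. Then there are at most $b$ loops
$\gamma_j$, which are $\theta r$-cells centered in $B(x,2r)$, such that
\begin{align*}
\Fill_\Omega(\gamma)\le C_2r^2+\sum_j\Fill_\Omega(\gamma_j)
\end{align*}
for every $\Omega\supset B(x,8r)$.
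\end{prop}
\begin{proof}
Put $s:=\theta r/(K+1)$. Divide $\gamma$ at points $y_j$, $j\in\Z/k$, into
$k\le5r/s$ arcs of length at most $s/4$. The ball $B(y_j,s/4)$ lies in both
$B(y_{j-1},s)$ and $B(y_j,s)$. By Proposition \ref{paths} $(1)$ there is a point
\begin{align*}
z_j\in B(y_j,s/4)\cap U(y_{j-1},s)\cap U(y_j,s).
\end{align*}
Join $z_j$ to $y_j$ by a minimal geodesic. The path
$z_j\to y_j\to y_{j+1}\to z_{j+1}$, whose middle part is the arc of $\gamma$,
lies in $B(y_j,s)$. Let $\sigma_j$ be the path which
Proposition \ref{paths} $(2)$ gives for it. These two paths form a
$\theta r$-cell $\gamma_j$ centered at $y_j$.

The concatenation $\gamma'$ of the $\sigma_j$ has length at most $5Kr$ and lies
in $B(z,4r)\cap\{R_\eps\ge\kappa s\}$. Let $\gamma''$ be given by
Lemma \ref{annulus}. It is freely homotopic to $\gamma$ in $B(z,6r)$, hence
contractible there. By $(ii)$ it is a $\theta r$-cell centered at $z$.
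The loops $\gamma_j$ and $\gamma''$ are $k+1\le b$ in number, and
\eqref{subadditive} together with the annulus gives the inequality.
\end{proof}

\section{Main result}\label{sec main}
\begin{prop}\label{cells}
An $r_0$-cell $\gamma$ centered at $x_0$, with $r_0\le\delta^2$, satisfies
\begin{align*}
\Fill_{B(x_0,12r_0)}(\gamma)\le C(n,\nu)r_0^2,\quad w(\gamma)\le C(n,\nu)r_0.
\end{align*}
\end{prop}
\begin{proof}
Put $r_k:=\theta^kr_0$, $\Omega:=B(x_0,12r_0)$ and $Q:=Q(n,\nu,1,\theta)$.
We build a tree with root $\gamma$ whose nodes of depth $k$ are $r_k$-cells.
Call a node of depth $k$ centered at $x$ good if $B(x,2r_k)$ contains a point
which is good at scale $r_k$, and bad otherwise. A good node has at most $b$
children, given by Proposition \ref{fine}. A bad node has at most $Q$ children,
given by Proposition \ref{coarse}. All centers lie in $B(x_0,3r_0)$, so both
propositions apply with this $\Omega$.

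Let $z$ be the center of any node, and let $x$ be the center of a bad ancestor
of depth $i$. The children of a bad node are centered in $B(x,r_i)$, hence
\begin{align*}
d(x,z)<r_i+\sum_{j>i}2r_j<2r_i.
\end{align*}
So $z$ is not good at scale $r_i$. By Lemma \ref{bad scales}, every node has at
most $J$ bad ancestors.

Give the root weight $1$, and divide the weight of each node equally among its
children. A node of depth $k$ has weight at least $Q^{-J}b^{-k}$, so there are
at most $Q^Jb^k$ such nodes. For large $k$ all of them are tiny.
By \eqref{theta},
\begin{align*}
\Fill_\Omega(\gamma)\le\sum_{i<k}Q^Jb^iC_2r_i^2+Q^Jb^kr_k^2
\le Q^J(2C_2+1)r_0^2.
\end{align*}
For the second estimate, apply Proposition \ref{coarse} at every step until all
loops are tiny. Then \eqref{width} gives $w(\gamma)\le(2Q+2)r_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{coarse} with $\min\{1/12,\delta^2/L\}$ in place of
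$\theta$, and apply Proposition \ref{cells} to the resulting cells. All discs
lie in $B(x,2r)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quadratic}]
Put $\ell_0:=s_0$, and let $\gamma$ be a nonconstant loop based at $x$. Its class
in $G(x,|\gamma|)$ has order $m\le N$ by Lemma \ref{groups}. Thus $\gamma^m$ is a
$\Lambda|\gamma|$-cell, and Theorem \ref{main} applies with $L=1$. Under the last
assumption, every rescaling of $X$ belongs to $\M(n,\nu)$.
\end{proof}

Next we pass to limit spaces, using the integral currents of \cite{AK}.
A loop which is contractible in the limit need not be approximated by
contractible loops, but the finiteness of the local groups takes care of this.

\begin{thm}\label{limit}
Let $X_\infty$ be a pointed Gromov-Hausdorff limit of manifolds
$X_i\in\M(n,\nu)$, and let $r\le s_0/2$. Every $r$-cell $\gamma$ in $X_\infty$
bounds an integral $2$-current in $X_\infty$ of mass at most $C(n,\nu)r^2$.
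\end{thm}
\begin{proof}
Let $x_i\in X_i$ converge to the center of $\gamma$. Triangulate a null-homotopy
of $\gamma$ more and more finely, approximate the vertices in $X_i$ and join them
by minimal geodesics. By a diagonal choice we obtain $2r$-Lipschitz loops
$\gamma_i\colon[0,1]\to B(x_i,2r)$ converging to $\gamma$, such that $\gamma_i$ is
homotopic in $B(x_i,2r)$ to a product of conjugates of loops of length $o(1)$.

In the group $G(x_i,2r)$ of order at most $N$, such a product can be shortened to
at most $N$ factors. By Lemma \ref{groups} the conjugating paths can be taken of
length at most $(6N+2)r$. Join $\gamma_i$ to $x_i$ by a minimal geodesic and
multiply it by the inverse of the shortened product. We get a loop of length at
most $C(n,\nu)r$ which is contractible in $B(x_i,2\Lambda r)$.
Theorem \ref{main} gives an integral current $T_i$ in $B(x_i,4\Lambda r)$ of mass
at most $C(n,\nu)r^2$, such that $\partial T_i-\gamma_i$ has mass $o(1)$.
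Embed these balls and their limit in one compact metric space. The compactness
and closure theorems \cite[Theorems 5.2 and 8.5]{AK} and the lower semicontinuity
of mass give the required current as a limit of the $T_i$.
\end{proof}

\begin{rem}\label{berger}
Regard $S^3$ as a principal $\R/\Z$-bundle over the unit sphere $(S^2,g)$, with a
connection $A$ such that $4\pi\,dA$ is the pullback of the area form. The Berger
metrics $g+k^{-2}A^2$, $k\in\Z_{>0}$, have positive Ricci curvature, diameter at
most $\pi+1$ and volume $4\pi/k$. The loop running $k$ times around a fiber has
length $1$, and the integral of $A$ along it is $k$. By Stokes' theorem every disc
it bounds has area at least $4\pi k$. So the constant in Theorem \ref{main} must
depend on $\nu$.
\end{rem}

\section{Applications to closed geodesics and minimal spheres}
\label{sec application}
In this section $X$ is closed, $p\in X$ and $I:=[0,1]$. Maps and families are
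smooth. Concatenations are made smooth by reparametrizing each factor to be
stationary near its ends, which changes neither length nor area.
For a smooth loop, the discs and homotopies of Theorem \ref{main} can be taken
smooth after increasing the bounds by $1$. For the homotopies one first passes to
inscribed geodesic polygons, and in both cases one mollifies.

\subsection{Shortening families}
Let $Y_1:=X$ and let $Y_2$ be the space of loops based at $p$. Denote by $o$ the
point $p\in Y_1$ or the constant loop in $Y_2$. A path $c$ in $Y_k$ is a map
$I^k\to X$, and we write $|c|$ for its length if $k=1$ and for its area if $k=2$.
This size is additive under concatenation, and a backtrack can be retracted
without increasing it. A path from $o$ to $o$ is called closed.
For $k=1$ the next lemma is essentially due to Nabutovsky and Rotman \cite{NR13}.

\begin{lem}\label{shorten}
Let $\{c_t\}_{t\in T}$ be a family of closed paths in $Y_k$, where $T$ is a closed
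manifold of dimension $q\ge0$. Assume that
\begin{itemize}
\item[$(a)$] every $c_t(s)$ is joined to $o$ by a path of size at most $A$,
\item[$(b)$] every closed path of size at most $2A+1$ can be contracted through
closed paths of size at most $W$.
\end{itemize}
Then $\{c_t\}$ is homotopic to a family of closed paths of size at most
$2(q+1)(W+3A+3)$.
\end{lem}
\begin{proof}
Fix $t_0$ and put $c:=c_{t_0}$. Divide $c$ at times $s_j$ into pieces of size at
most $1$, and choose paths $b_j$ from $c(s_j)$ to $o$ by $(a)$. For
$s\in[s_{j-1},s_{j+1}]$, let $b_j^s$ follow $c$ from $c(s)$ to $c(s_j)$ and then
follow $b_j$. At the midpoint $s$ of $[s_j,s_{j+1}]$ the closed path
$(b_j^s)^{-1}b_{j+1}^s$ has size at most $2A+1$. By $(b)$ there are homotopies
\begin{align*}
b_j^s\simeq b_j^s\,(b_j^s)^{-1}\,b_{j+1}^s\simeq b_{j+1}^s
\end{align*}
through paths of size at most $W+3A+2$. Move along $c$, pausing briefly at each
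midpoint to perform this homotopy. We get paths $B_s$ from $c(\sigma(s))$ to $o$,
depending smoothly on $s\in I$, where $\sigma$ is as close to the identity as we
wish. For $t$ near $t_0$, precede $B_s$ by the geodesic homotopy from $c_t(s)$ to
$c(s)$ and by the piece of $c$ from $s$ to $\sigma(s)$. This gives a smooth family
of paths from $c_t(s)$ to $o$ of size at most $W':=W+3A+3$.

Cover $T$ by open sets $V_1,\ldots,V_l$, with multiplicity at most $q+1$, such that
a family $\beta^\alpha_{t,s}$ of this kind is given for
$(t,s)\in V_\alpha\times I$. Take a subordinate partition of unity $\phi_\alpha$,
and functions $0\le\psi_\alpha\le1$ supported in $V_\alpha$ and equal to $1$ on the
support of $\phi_\alpha$. Put $\tau_0:=0$ and
$\tau_\alpha:=\phi_1(t)+\cdots+\phi_\alpha(t)$.
For $\lambda\in I$, replace the piece of $c_t$ over $[\tau_{\alpha-1},\tau_\alpha]$
by the concatenation of three paths. The first follows
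$\beta^\alpha_{t,\tau_{\alpha-1}}$ up to time $\lambda\psi_\alpha(t)$. The second is
\begin{align*}
s\mapsto\beta^\alpha_{t,s}(\lambda\psi_\alpha(t)),\quad
\tau_{\alpha-1}\le s\le\tau_\alpha,
\end{align*}
and the third returns to $c_t(\tau_\alpha)$ along $\beta^\alpha_{t,\tau_\alpha}$.
For $t\notin V_\alpha$ all three are constant.
At $\lambda=0$ we have a reparametrization of $c_t$. At $\lambda=1$ the second path
is constant, since either $\psi_\alpha(t)=1$ or $\phi_\alpha(t)=0$. Hence the final
size is at most $2(q+1)W'$.
\end{proof}

\subsection{Min-max}
We need the following form of the classical existence theorems.

\begin{prop}\label{minmax}
Let $a>0$, and let $\{f_t\colon S^k\to X\}_{t\in T}$ be a family, parametrized by a
closed manifold, of maps of length $(k=1)$ or area $(k=2)$ less than $a$. Suppose
that $X$ has no nonconstant closed geodesic of length at most $a$, respectively no
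nonconstant harmonic $2$-sphere of area at most $a$. Then $\{f_t\}$ can be deformed
to a family of constant maps. For $k=2$ the deformation can be taken through maps of
area less than $a$.
\end{prop}
\begin{proof}
For $k=1$ this is Birkhoff's curve shortening \cite{Klingenberg}.
For $k=2$ we reduce it to \cite{SU}, comparing area and energy as in \cite{CM}.
Let $g_0$ be the round metric. Uniformize the metrics $f_t^*g+\eta g_0$ by
diffeomorphisms fixing three points. These depend continuously on $t$, and they are
joined to the identity by scaling the Beltrami coefficients \cite{AB}. After this
reparametrization the energy of $f_t$ is at most the area of $f_t^*g+\eta g_0$,
which is less than $a$ for small $\eta$.

For $\alpha>1$ the functional
\begin{align*}
E_\alpha(f):=\frac12\int_{S^2}\left((1+|df|^2)^\alpha-1\right)
\end{align*}
dominates the energy and the area, and $E_\alpha(f_t)<a$ for $\alpha$ near $1$.
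By \cite{SU}, it satisfies the Palais-Smale condition on $W^{1,2\alpha}(S^2,X)$.
Also by \cite{SU}, nonconstant critical points with $E_{\alpha_i}\le a$ and
$\alpha_i\to1$ would produce a nonconstant harmonic sphere of energy at most $a$.
So for $\alpha$ near $1$ there is no such critical point, and the family can be
deformed, without increasing $E_\alpha$, until $E_\alpha$ is arbitrarily small.
By the Sobolev embedding the maps then have small images. They are contracted to
their values at a fixed point of $S^2$ along geodesics, with small area.
The area is continuous on $W^{1,2\alpha}$, so the deformation can be smoothed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{application}]
If $X$ is not simply connected, a shortest noncontractible loop is a closed geodesic
of length at most $2D$. By \cite{Anderson}, the manifolds under consideration have
only finitely many isomorphism types of fundamental groups. So if $\pi_1(X)$ is
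finite, the diameter of the universal cover is bounded in terms of $n,v,D$.
Thus we may assume that $X$ is simply connected.

By volume comparison, $X\in\M(n,\nu)$ for some $\nu=\nu(n,v,D)$. Apply
Theorem \ref{main} with $r=D+1$. For every $\ell$ there is $F(\ell)$, depending only
on $\ell,n,v,D$, such that each loop of length at most $\ell$ bounds a disc of area
at most $F(\ell)$ and contracts through based loops of length at most $F(\ell)$.

By the Hurewicz theorem $\pi_m(X)\neq0$ for some $2\le m\le n$. Represent a nonzero
element by a family of loops at $p$ parametrized by $S^{m-1}$.
Lemma \ref{shorten}, with $k=1$, $A=D$ and $W=F(2D+1)$, reduces all lengths to at
most $\ell_1=\ell_1(n,v,D)$. The evaluation fibration ${\rm Map}(S^k,X)\to X$ has a
section by constant maps. Therefore an essential spherical family of based maps
cannot be deformed to a family of constant maps. By Proposition \ref{minmax} there
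is a nonconstant closed geodesic of length at most $\ell_1+1$.

Contract the loop at the base point of $S^{m-1}$, and insert this contraction over a
small ball around that point. We get an essential based map $S^{m-1}\to Y_2$ whose
loops have length at most $\ell_2:=\max\{\ell_1,F(\ell_1)\}$. Regard it as an
essential family of closed paths in $Y_2$, parametrized by $S^{m-2}$, or by a point
if $m=2$. A disc bounded by a based loop is swept out by based loops. Hence
condition $(a)$ of Lemma \ref{shorten} holds for $k=2$ with $A:=F(\ell_2)$.

If there is a nonconstant harmonic sphere of area at most $2A+2$, we keep it.
Otherwise Proposition \ref{minmax} contracts every sphere of area at most $2A+1$
through spheres of area less than $2A+2$. Conjugating by the track of the base point
makes this contraction based, and adds no area. Thus $(b)$ holds with $W=2A+2$, and
Lemma \ref{shorten} gives an essential family of spheres of area at most $10n(A+1)$.
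By Proposition \ref{minmax} there is a nonconstant harmonic sphere of area at most
$10n(A+1)+1$. In either case the area is bounded in terms of $n,v,D$. Nonconstant
harmonic $2$-spheres are branched minimal immersions \cite{SU}, which completes the
proof.
\end{proof}

\end{document}
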